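\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\epsilon{\varepsilon}
\def\mf{\mathfrak}
\def\mc{\mathcal}
\def\ad{\operatorname{ad}}
\def\Ad{\operatorname{Ad}}
\def\dist{\operatorname{dist}}
\def\htop{h_{\operatorname{top}}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title{Slow Entropy of Time Changes of Unipotent Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kanigowski, Vinhage and Wei showed that the polynomial slow entropy of a unipotent flow is an integer $R$ determined by the Jordan form of its generator. We extend their theorem to smooth time changes of unipotent flows on finite volume quotients of semisimple groups $G$. The metric slow entropy of a time change is at least $R$, and the excess is governed by the ergodic integrals of the derivatives of the time change along the centralizer. We compute it for every smooth time change when $G=SO(n,1)$, and when $G$ is simple of higher rank and the generator is not a highest root vector. In these cases the generic value is $R+\frac12(\dim G-3)$. We also show that the topological and metric slow entropies of a time change can differ.
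\end{abstract}

\section{Introduction}

Unipotent flows are the model examples of parabolic dynamics, and their smooth time changes are the closest examples which are not homogeneous. All of these flows have zero entropy. Their complexity is measured by the \emph{slow entropy} of Katok and Thouvenot \cite{KT}, taken in the polynomial scale.

Kanigowski, Vinhage and Wei \cite{KVW1} proved that the metric and topological slow entropies of a quasi-unipotent flow on a finite volume homogeneous space both equal $R=\sum m_i(m_i+1)/2$, where $m_i+1$ are the sizes of the Jordan blocks of the generator in the adjoint representation. The topological statement for nilsystems is due to Host, Kra and Maass \cite{HKM}. The theorem has since been extended to abelian unipotent actions by Kanigowski, Kunde, Vinhage and Wei \cite{KKVW}, and to $S$-arithmetic spaces by Imomov \cite{Im}. All of these results concern actions by translations.

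Time changes of unipotent flows have been studied mainly for their rigidity \cite{Ra,Ta,AFR,LW} and mixing \cite{Rav}. The only information on their slow entropy that we know of comes from the Kakutani invariant computed in \cite{KVW2}, which gives the lower bound $R-3$ on compact quotients and $R-4$ in general. That invariant is the same for all time changes of a given flow.

We show that slow entropy does depend on the time change, and we compute it. Two orbits which stay close for a long time differ essentially by a slowly varying element $Z$ of the centralizer. After a time change $\tau$, one of them lags behind the other by an ergodic integral of $Z\tau$. If this integral has size $\sqrt T$, a Bowen ball shrinks by $T^{-1/2}$ in the corresponding direction. The main difficulty is that Hamming distances ignore rare events, so the integral must be large with probability bounded below, and not only in $L^2$. We obtain this from a fourth moment bound, proved by combining the square function estimate for the cone of Guth, Wang and Zhang \cite{GWZ} with the spectral gap.

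\paragraph{Plan of the paper.}
Sections \ref{sec:def}--\ref{sec:examples} contain the definitions, the main theorems and examples. Section \ref{sec:prelim} collects standard tools. In Section \ref{sec:integrals} we study ergodic integrals of derivatives along the centralizer. The upper bounds are proved in Section \ref{sec:upper} and the lower bound in Section \ref{sec:lower}. In Section \ref{sec:compute} we evaluate the resulting formula and treat the examples.

\subsection{Definition of the Invariants}\label{sec:def}

Let $\psi$ be a flow on a manifold preserving a probability measure, and let $\mc P$ be a finite measurable partition. The \emph{Hamming distance} between $x$ and $y$ at time $T$ is the proportion of $t\in[0,T]$ for which $\psi_tx$ and $\psi_ty$ lie in different atoms. Let $N(\mc P,T,\epsilon)$ be the least number of Hamming balls of radius $\epsilon$ covering measure more than $1-\epsilon$. For a compact set $K$, let $N_K(T,\epsilon)$ be the least number of $\epsilon$-balls for the Bowen metric $\sup_{0\le t\le T}\dist(\psi_tx,\psi_ty)$ covering $K$. The \emph{metric} and \emph{topological slow entropies} are
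\[
h_m(\psi)=\sup_{\mc P}\lim_{\epsilon\to0}\limsup_{T\to\infty}\frac{\log N(\mc P,T,\epsilon)}{\log T},\qquad
\htop(\psi)=\sup_K\lim_{\epsilon\to0}\limsup_{T\to\infty}\frac{\log N_K(T,\epsilon)}{\log T}.
\]

\subsection{Statement of the Main Theorems}

Throughout, $G$ is a connected semisimple linear Lie group of dimension $d$ with Lie algebra $\mf g$, and $\Gamma$ is a lattice. The space $M=\Gamma\backslash G$ carries the Haar probability measure $\mu$ and a metric induced by a left-invariant metric on $G$. We fix an $\ad$-nilpotent $U\in\mf g$ which lies in no proper ideal, and write
\[
u_r=\exp(rU),\qquad I_Lf(x)=\int_0^Lf(xu_r)\,dr .
\]
Let $\mc C$ be the space of smooth real functions on $M$ which are bounded together with all their left-invariant derivatives, with the topology given by the norms $\|\cdot\|_{C^N}$. A \emph{time change} is a function $\tau\in\mc C$ with $\inf\tau>0$. It defines the flow
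\[
\varphi^\tau_t(x)=xu_s,\qquad\text{where } I_s\tau(x)=t,
\]
which preserves $\mu_\tau=\tau\mu/\mu(\tau)$. Metric slow entropy always refers to this measure.

As in \cite{KVW1}, a Jordan block of $\ad_U$ of size $m+1$ is a \emph{chain of depth $m$}, and $R=\sum m_i(m_i+1)/2$, where $m_i$ are the depths. Put
\[
\mf c=\ker\ad_U,\qquad \mf c_k=\mf c\cap\operatorname{im}\ad_U^k\quad(k\ge0).
\]
Then $\dim\mf c_k$ is the number of chains of depth at least $k$, and $\sum_k\dim\mf c_k=d$.

\begin{definition}
The \emph{deviation exponent} of $Z\in\mf c$ is
\[
\beta(Z)=\inf\{\beta\ge0:\ \|I_L(Z\tau)\|_2=O(L^\beta)\text{ as }L\to\infty\}.
\]
The sets $\{\beta\le t\}$ are subspaces containing $U$, and we put $\mf z_\tau=\{Z\in\mf c:\beta(Z)=0\}$. For a subspace $\mf e\subset\mf c$ let
\[
\Lambda_\tau(\mf e)=\sum_{k\ge0}\ \min\Big\{\sum_i\beta(Z_i):\ (Z_i)\text{ is a basis of }\mf e\cap\mf c_k\Big\}.
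\]
\end{definition}

\begin{theorem}\label{thm:general}
For every time change $\tau$,
\[
R\le R+\Lambda_\tau(\mf c_2)\le h_m(\varphi^\tau)\le R+\Lambda_\tau(\mf c),
\qquad h_m(\varphi^\tau)\le\htop(\varphi^\tau)\le R+d-3 .
\]
In particular, $h_m(\varphi^\tau)=R+\Lambda_\tau(\mf c)$ if all chains have depth at least $2$. For $Z\in\mf c_2$, the exponent $\beta(Z)$ is $0$ if $Z\tau$ is an $L^2$ coboundary and $1/2$ otherwise. If $\mf c_2\ne\R U$, then $h_m(\varphi^\tau)\ge R+3/2$ for an open and dense set of $\tau$.
\end{theorem}

For constant $\tau$ this gives the value $h_m=R$ of \cite{KVW1}. The next theorem gives the exact value in the presence of short chains. Call $U$ a \emph{highest root vector} if it is conjugate into the root space of the highest restricted root.

\begin{theorem}\label{thm:exact}
Suppose that $G$ is simple of real rank at least $2$ and $U$ is not a highest root vector, or that $\mf g=\mf{so}(n,1)$ with $n\ge3$. Then for every time change $\tau$,
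\[
h_m(\varphi^\tau)=R+\Lambda_\tau(\mf c)=
\begin{cases}
R&\text{if }\mf z_\tau=\mf c,\\[2pt]
R+\frac12\,(d-2-\dim\mf z_\tau)&\text{otherwise.}
\end{cases}
\]
In the second case $\mf z_\tau\cap\mf c_1=\R U$. For an open and dense set of $\tau$ we have $\mf z_\tau=\R U$, and so
\[
h_m(\varphi^\tau)=R+\frac{\dim G-3}{2}.
\]
\end{theorem}

\begin{remark}
The theorem of \cite{KVW1} allows non-semisimple groups and generators with a compact part; we do not treat time changes of those flows. We also do not know whether $h_m(\varphi^\tau)=R+\Lambda_\tau(\mf c)$ always holds in our setting. For instance, for a rank one matrix $U\in\mf{sl}(3,\R)$ we only have the bounds of Theorem \ref{thm:general}.
\end{remark}

\subsection{Examples}\label{sec:examples}

\begin{corollary}\label{cor:examples}
\begin{enumerate}[(i)]
\item Every time change of a horocycle flow has $h_m=\htop=3$.
\item If $G=SL(2,\mathbb C)$, every time change has $h_m=6$ or $h_m=15/2$, and both values occur.
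\item If $G=SL(n,\R)$ and the matrix $U$ has rank at least $3$, then $h_m(\varphi^\tau)=R$ if and only if $\tau$ is measurably cohomologous to a constant. If $n\ge4$ and $U$ is a single Jordan block, every other time change has
\[
h_m(\varphi^\tau)=\tfrac16n(n-1)(4n+1)+\tfrac12(n^2-4).
\]
\end{enumerate}
\end{corollary}

The equality of the two slow entropies in \cite{KVW1} does not extend to time changes.

\begin{proposition}\label{prop:failure}
Let $G=SL(n,\R)$ with $n\ge8$, $\Gamma=SL(n,\Z)$ and $U=E_{12}+E_{34}$. There is a time change with $\htop(\varphi^\tau)>h_m(\varphi^\tau)$.
\end{proposition}

\section{Preliminaries on Homogeneous Spaces}\label{sec:prelim}

The letters $C,c$ denote positive constants which may change from line to line and do not depend on the time scales. Dividing by a finite group, we assume that $\Gamma$ meets the center of $G$ trivially. We write $\pi(g)f(x)=f(xg)$.

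\subsection{Chains and Polynomials}

Complete $U$ to a triple with $[H,U]=2U$, $[H,V]=-2V$, $[U,V]=H$, spanning a subalgebra $\mf s$. The corresponding closed subgroup $S$ is an image of $SL(2,\R)$, and we write its elements as matrices, with $u_r$ upper triangular. Put $a_b=\exp(bH)$. Let $\mf g_j$ be the eigenspaces of $\ad_H$, and let $\mf w$ be the orthogonal complement of $\mf s$ for the Killing form.

Choose a basis $Y_{i,j}\in\mf g_{m_i-2j}$, $0\le j\le m_i$, with $[Y_{i,j},U]=Y_{i,j-1}$ and $Y_{i,0}\in\mf c$, such that one chain spans $\mf s$ and the others span $\mf w$. We declare it orthonormal. Note that $\mf c_k=\mf c\cap\mf g_{\ge k}$ is an ideal of $\mf n=\mf c\oplus\R H$. If $n$ lies in the connected group with Lie algebra $\mf n$, then $\Ad(n^{-1})U=tU$ for some $t>0$, and
\begin{equation}\label{eq:commute}
I_L(\pi(n)f)=t^{-1}\pi(n)I_{tL}f .
\end{equation}

Let $\mf P$ be the $d$-dimensional space of polynomials $Z(\rho)=\sum_k\rho^kZ_k$ with $Z_k\in\mf c_k$, and let $\mf P_{\mf w}$ consist of those with values in $\mf w$. Polynomials in $\rho$ carry the supremum norm on $[0,1]$. For $Z=\sum p_iY_{i,0}\in\mf P$ and $L\ge1$ put $X_L(Z)=\sum L^{-j}p_i^{(j)}(0)Y_{i,j}$. The linear isomorphism $X_L:\mf P\to\mf g$ has determinant proportional to $L^{-R}$, and by Taylor's formula
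\begin{equation}\label{eq:shear}
\Ad(u_{-r})X_L(Z)=\sum_{i,j}L^{-j}p_i^{(j)}(r/L)Y_{i,j}=Z(r/L)+O(\|Z\|/L),\qquad|r|\le2L .
\end{equation}
This is the description of Bowen balls in \cite{KVW1}. We also use the inequalities of Remez and of the Markov brothers: if a polynomial $p$ of bounded degree satisfies $|p|\le B$ on a subset of $[0,L]$ of measure $L/2$, then $|p|\le CB$ and $|p'|\le CB/L$ on $[0,L]$.

\subsection{The Spectral Gap}

The group $G$ has no compact factors, and $S$ projects nontrivially to every simple factor. A finite cover of $M$ is a product of irreducible quotients, each of which has a strong spectral gap (see the introduction of \cite{KS}). Hence a dense set of vectors of mean zero has matrix coefficients in $L^p(S)$ for some $p<\infty$. For $\ell\ge1$ put
\[
\Theta_\ell=\ell U-\ell^{-1}V,\qquad\|F\|_{(\ell)}=\|F\|_2+\|\Theta_\ell F\|_2,\qquad b_\ell=a_{(\log\ell)/2}.
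\]
There is $\kappa\in(0,1)$ such that, for real $F,F'$,
\begin{equation}\label{eq:gap}
|\inner{\pi(u_r)F}{F'}-\mu(F)\mu(F')|\le C(1+|r|/\ell)^{-\kappa}\|F\|_{(\ell)}\|F'\|_{(\ell)} .
\end{equation}
For $\ell=1$ this is the bound of \cite{CHH} summed over the $SO(2)$-types, and the general case follows by conjugating with $b_\ell$. Consequently
\begin{equation}\label{eq:mean}
\|L^{-1}I_LF-\mu(F)\|_2\le C(\ell/L)^{\kappa/2}\|F\|_{(\ell)} .
\end{equation}

\subsection{The Mean Metric}

Put $\bar d_T(x,y)=\frac1T\int_0^T\min\{1,\dist(\varphi^\tau_tx,\varphi^\tau_ty)\}\,dt$. Let $N(T,\epsilon)$ be the least number of $\bar d_T$-balls of radius $\epsilon$ covering $\mu_\tau$-measure more than $1-\epsilon$.

\begin{lemma}\label{lem:meanmetric}
$h_m(\varphi^\tau)=\lim_{\epsilon\to0}\limsup_{T\to\infty}\log N(T,\epsilon)/\log T$. In particular $h_m\le\htop$.
\end{lemma}

\begin{proof}
Suppose $\mu_\tau(K)>1-\epsilon^2/10$, and call a point good if it spends a proportion at least $1-\epsilon/5$ of $[0,T]$ in $K$. Good points have measure at least $1-\epsilon/2$.

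Given $\mc P$, take for $K$ a union of compact subsets of the atoms, at mutual distances at least $\delta\in(0,1)$. Two good points in one $\bar d_T$-ball of radius $\epsilon\delta/5$ have Hamming distance less than $\epsilon$. So $N(\mc P,T,\epsilon)\le N(T,\epsilon\delta/5)$.

Conversely, take $K$ compact and let $\mc P$ consist of $M\setminus K$ and sets of diameter less than $\epsilon/5$. Two good points in one Hamming ball of radius $\epsilon/5$ have $\bar d_T<\epsilon$. So $N(T,\epsilon)\le N(\mc P,T,\epsilon/5)$.
\end{proof}

\section{Ergodic Integrals of Derivatives along the Centralizer}\label{sec:integrals}

\subsection{The Variance}

For $g\in\mc C$ put $\sigma(g)=\limsup_{L\to\infty}L^{-1/2}\|I_Lg\|_2$. This is a seminorm on the space where it is finite.

\begin{lemma}\label{lem:decay}
Let $Z\in\mf c_2$. There is $\epsilon_0>0$ such that for $f\in\mc C$ and $|t|\ge\max\{1,|s|/\epsilon_0\}$,
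\[
|\inner{\pi(u_t\exp sZ)Zf}{Zf}|\le C\|f\|_{C^3}^2|t|^{-2-\kappa}.
\]
\end{lemma}

\begin{proof}
Since $[\mf g_{\ge0},U]=\mf g_{\ge2}$, the map $Y\mapsto\Ad(\exp Y)U$ from $\mf g_{\ge0}$ to $\mf g_{\ge2}$ is a submersion at $0$. So there is a smooth curve $p_\epsilon\in\exp\mf g_{\ge0}$ with
\begin{equation}\label{eq:conj}
\Ad(p_\epsilon)U=U+\epsilon Z,\qquad|\epsilon|\le\epsilon_0 .
\end{equation}
We may assume $\mu(f)=0$. With $f_\epsilon=\pi(p_\epsilon^{-1})f$ we have
$\inner{\pi(u_t\exp sZ)f}{f}=\inner{\pi(u_t)f_{s/t}}{f_{s/t}}$. Differentiate twice in $s$ and apply \eqref{eq:gap} with $\ell=1$.
\end{proof}

For the other directions of $\mf c$ we use the following condition. It is verified in Section \ref{sec:verify} under the hypotheses of Theorem \ref{thm:exact}.

\begin{definition}
\emph{Condition} (M) holds if $\mf c_2\neq\R U$ and there is $N$ such that for all $Z\in\mf c$ and $f\in\mc C$:
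\begin{enumerate}[(M1)]
\item $|\inner{\pi(u_t)Zf}{Zf}|\le C_{Z,\epsilon}\|f\|_{C^N}^2(1+|t|)^{-2+\epsilon}$ for every $\epsilon>0$;
\item for every $Y\in\mf c_1\setminus\R U$, the integral $\int_\R|\inner{\pi(u_t\exp sY)Zf}{Zf}|\,dt$ is finite for all $s$ and tends to $0$ as $|s|\to\infty$.
\end{enumerate}
We put $\mf d=\mf c$ if (M) holds, and $\mf d=\mf c_2$ otherwise.
\end{definition}

Since $\|I_Lg\|_2^2=\int(L-|t|)_+\inner{\pi(u_t)g}{g}\,dt$, for $Z\in\mf d$ and $f\in\mc C$ we get
\begin{equation}\label{eq:variance}
\|I_L(Zf)\|_2^2=\sigma(Zf)^2L+O(L^\epsilon),\qquad\sigma(Zf)\le C\|Z\|\,\|f\|_{C^N},
\end{equation}
with error $O(1)$ if $Z\in\mf c_2$. So on $\mf d$ the exponent $\beta(Z)$ is $0$ if $\sigma(Z\tau)=0$ and $1/2$ otherwise. For $Z\in\mf c_2$, the first case occurs exactly when $I_L(Z\tau)$ is bounded in $L^2$, that is, when $Z\tau$ is an $L^2$ coboundary. We also record that, by Young's inequality,
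\begin{equation}\label{eq:young}
\Big\|L^{-1/2}\int w(r/L)\,\pi(u_r)g\,dr\Big\|_2^2\le\|w\|_{L^2(\R)}^2\int|\inner{\pi(u_t)g}{g}|\,dt .
\end{equation}

Call $g$ \emph{band-limited} if $g=\int\psi(s)\pi(\exp sY)g_0\,ds$, where $g_0\in\mc C$, $Y\in\mf c_2$ is an eigenvector of $\ad_H$, and $\psi$ is real and even with $\hat\psi\in C_c^\infty(\R\setminus\{0\})$. Since $\Ad(\exp sY)$ is polynomial in $s$ and $\psi$ is the derivative of a Schwartz function, such a $g$ belongs to $Y\mc C$.

\begin{lemma}\label{lem:band}
For $Z\in\mf d$, the function $Z\tau$ is a limit in the seminorm $\sigma$ of finite sums of band-limited functions.
\end{lemma}

\begin{proof}
We may assume that $Z$ is an eigenvector of $\ad_H$. If $Z\in\mf c_2$ take $Y=Z$. Otherwise (M) holds, and we take any eigenvector $Y\in\mf c_2\setminus\R U$. Let $g_0=Z\tau$, and let $\nu_L$ be the spectral measure of $L^{-1/2}I_Lg_0$ for the group $\pi(\exp sY)$. The Fourier transforms of the $\nu_L$ converge pointwise to
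\[
k(s)=\int\inner{\pi(u_t\exp sY)g_0}{g_0}\,dt,
\]
and their second moments $L^{-1}\|I_LYg_0\|_2^2$ are bounded. So $\nu_L$ converges weakly to a measure $\nu$ with $\hat\nu=k$. For $g$ as above, $\sigma(g_0-g)^2=\int|1-\hat\psi|^2d\nu$. It therefore suffices to show that
\[
\nu(\{0\})=\lim_{A\to\infty}A^{-2}\int(A-|s|)_+k(s)\,ds
\]
vanishes. In the second case this follows from (M2). In the first, the integrand defining $k$ is $-\partial_s^2\inner{\pi(u_t\exp sZ)\tau}{\tau}$. Its integral against $(A-|s|)_+\,ds$ is $O(1)$ for every $t$, by integration by parts, and is $O(A^2t^{-2})$ for $|t|\ge A/\epsilon_0$, by Lemma \ref{lem:decay}. The total is $O(A)$.
\end{proof}

\subsection{A Fourth Moment Bound}

We use \cite[Theorem 1.1]{GWZ} in the following form. It results from a linear change of variables and a partition of $\Xi$ into finitely many pieces.

\begin{theorem}[Guth--Wang--Zhang]\label{thm:GWZ}
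Let $\Xi\subset\R\setminus\{0\}$ be compact and let $K\ge1$ be an integer. Suppose that $F_j\in L^4(\R^3)$, $|j|\le K$, has Fourier support in the $K^{-2}$-neighborhood of $\{\xi(1,\rho,\rho^2):\xi\in\Xi,\ |K\rho-j|\le1\}$. Then for every $\epsilon>0$,
\[
\Big\|\sum F_j\Big\|_4\le C_{\epsilon,\Xi}K^\epsilon\Big\|\Big(\sum|F_j|^2\Big)^{1/2}\Big\|_4 .
\]
\end{theorem}

Fix a band-limited $g$, with direction $Y$. For a smooth real $\phi$ supported in $[-1,1]^2$ and $L\ge1$ put
\[
\Phi_L^\phi(x)=L^{-1/2}\iint\phi(r/L,b)\,g(xu_ra_b)\,dr\,db .
\]
By Lemma \ref{lem:decay} and \eqref{eq:young}, $\|\Phi_L^\phi\|_2\le C\|\phi\|_\infty$. The average over $b$ makes this family stable under $\Theta_L$. Indeed, $\Ad(u_{-r})V=V-rH-r^2U$, so the derivative of $x\mapsto g(xu_ra_b)$ along $V$ is $-(r\partial_b+r^2\partial_r)g(xu_ra_b)+O(1)$. Integration by parts gives
\begin{equation}\label{eq:theta}
\Theta_L\Phi_L^\phi=\Phi_L^{\phi^\sharp}+O(\|\phi\|_\infty),\qquad
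\phi^\sharp=-\partial_\rho\big((1+\rho^2)\phi\big)-\rho\,\partial_b\phi .
\end{equation}
Let $\mc G(A)$ be the set of $\phi$ as above with $|\partial^\alpha\phi|\le A^{|\alpha|}(|\alpha|!)^2$ for all multi-indices $\alpha$. By the Leibniz rule and the inequality $(n+1)^2\le4^n$, we have $\mc G(A)\mc G(A')\subset\mc G(A+A')$, and first derivatives of elements of $\mc G(A)$ lie in $A\,\mc G(4A)$.

\begin{proposition}\label{prop:L4}
For every $A$, the norms $\|\Phi_L^\phi\|_4$ are bounded uniformly in $L\ge1$ and $\phi\in\mc G(A)$.
\end{proposition}

The proof is an induction on scales, in the spirit of Pramanik and Seeger \cite{PS}. At each step the spectral gap gains more than Theorem \ref{thm:GWZ} loses.

\begin{proof}
Fix $L_0$ and let $m(A)$ be the supremum of $\|\Phi_L^\phi\|_4$ over $1\le L\le L_0$ and $\phi\in\mc G(A)$. Trivially $m(A)\le C\sqrt{L_0}$. We claim that for all large $A$ and all integers $K\ge1$,
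\begin{equation}\label{eq:recursion}
m(A)\le CK^C+CAK^{-\kappa/8}\,m(9A),
\end{equation}
with $C$ independent of $A$, $K$ and $L_0$. Taking $K=\lceil A^{24/\kappa}\rceil$ then gives $m(A)\le A^C+A^{-1}m(9A)$ for large $A$. By iteration $m(A)\le\sum_{j\ge0}(9^jA)^C\prod_{i<j}(9^iA)^{-1}$, which is finite and independent of $L_0$.

To prove the claim, let $\phi\in\mc G(A)$. If $L<K$ the trivial bound suffices, so assume $\ell=L/K\ge1$. Fix a Gevrey function $0\le\chi\le1$ of order $2$, supported in $[-1,1]$, with $\sum_j\chi(\rho-j)=1$. Put $\phi_j(\rho,b)=\chi(\rho)\phi((\rho+j)/K,b)$. For large $A$ we have $\phi_j\in\mc G(2A)$ and $\phi_j^\sharp\in CA\,\mc G(9A)$. Moreover
\[
\Phi_L^\phi=K^{-1/2}\sum_{|j|\le K}G_j,\qquad G_j=\pi(u_{j\ell})\Phi_\ell^{\phi_j}.
\]

Identify $p\in\R^3$ with the polynomial $p_0+p_1\rho+p_2\rho^2$. Since $Y\in\mf c_2$, we have $pY\in\mf P$. Define
\[
\tilde G_j(x,p)=\ell^{-1/2}\iint\chi(r/\ell-j)\,\phi(r/L,b)\,g\big(xu_r\exp(p(r/L)Y)a_b\big)\,dr\,db .
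\]
As $\ad_Y$ is nilpotent, the formula for the differential of $\exp$ and Gronwall's inequality give
$\min\{1,\dist(\exp(sY+E),\exp sY)\}\le C(1+|s|)^C\|E\|$ for all $s\in\R$ and $E\in\mf g$. With \eqref{eq:shear} this yields
\begin{equation}\label{eq:model}
|G_j(x\exp X_L(pY))-\tilde G_j(x,p)|\le C(1+|p|)^C .
\end{equation}
For $z\in M$ and $|b|\le1$, the bounded function $s\mapsto g(z\exp(sY)a_b)$ has Fourier support in a fixed compact set $\Xi\subset\R\setminus\{0\}$, because $Y$ is an eigenvector of $\ad_H$. So $\tilde G_j(x,\cdot)$ has Fourier support in the $j$th sector of Theorem \ref{thm:GWZ}.

Let $W(p)=K^{-3/2}W_0(p/K^2)$, where $W_0$ is a Schwartz function with $\|W_0\|_4=1$ and Fourier support in the unit ball. Apply Theorem \ref{thm:GWZ} with $\epsilon=\kappa/8$ to the functions $W\tilde G_j(x,\cdot)$ and integrate the fourth power over $x$. By \eqref{eq:model} and the invariance of $\mu$ under $\exp X_L(pY)$,
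\begin{equation}\label{eq:square}
\|\Phi_L^\phi\|_4\le CK^{\kappa/8}\Big\|K^{-1}\sum G_j^2\Big\|_2^{1/2}+CK^C .
\end{equation}
Now $G_j^2=\pi(u_{j\ell})F_j$, where $F_j=(\Phi_\ell^{\phi_j})^2$ has mean at most $C$. Expanding the square and using \eqref{eq:gap},
\[
\Big\|K^{-1}\sum G_j^2\Big\|_2^2\le C+CK^{-\kappa}\max_j\|F_j\|_{(\ell)}^2 .
\]
By H\"older's inequality and \eqref{eq:theta},
\[
\|F_j\|_{(\ell)}^{1/2}\le\|\Phi_\ell^{\phi_j}\|_4+\|\Theta_\ell\Phi_\ell^{\phi_j}\|_4\le C+CA\,m(9A).
\]
Substituting in \eqref{eq:square} proves \eqref{eq:recursion}.
\end{proof}

\subsection{Non-Concentration}

For each $k$ choose a complement $\mf q_k\subset\mf w$ to $\mf z_\tau\cap\mf d\cap\mf c_k$ in $\mf d\cap\mf c_k$. This is possible because $U\in\mf z_\tau$. Put $\mf Q=\bigoplus_k\rho^k\mf q_k\subset\mf P_{\mf w}$, so that
\begin{equation}\label{eq:dimQ}
\dim\mf Q=2\Lambda_\tau(\mf d).
\end{equation}

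\begin{proposition}\label{prop:nonconc}
Put $\ell=L/\log L$. There is $c_0\in(0,1)$ such that for all large $L$, all $x$ in a set of measure at least $0.9$, and all $W\in\mf Q$,
\[
\big|\{s\in[0,L]:\ |I_\ell(W(s/L)\tau)(xu_s)|\ge c_0\|W\|\sqrt\ell\,\}\big|\ge c_0L .
\]
\end{proposition}

\begin{proof}
For $Z\in\mf d$ put $\xi_\ell^Z=\ell^{-1/2}I_\ell(Z\tau)$. We first show that for every $\epsilon>0$ there are functions $\Psi_\ell$ with
\begin{equation}\label{eq:approx}
\limsup_{\ell\to\infty}\|\xi_\ell^Z-\Psi_\ell\|_2\le\epsilon,\qquad
\sup_\ell\big(\|\Psi_\ell\|_4+\|\Theta_\ell\Psi_\ell\|_2\big)<\infty .
\end{equation}
By Lemma \ref{lem:band} it is enough to do this with a band-limited $g=Yf$ in place of $Z\tau$. If $\phi_2$ is a Gevrey bump of integral one concentrated near $0$, then $\int\phi_2(b)\pi(a_b)g\,db$ is $\sigma$-close to $g$, by \eqref{eq:variance}. Let $\phi_1$ be a Gevrey function supported in $[0,1]$ and close to $1_{[0,1]}$ in $L^2(\R)$. Then $\Psi_\ell=\Phi_\ell^{\phi_1\otimes\phi_2}$ satisfies \eqref{eq:approx}, by \eqref{eq:young}, \eqref{eq:theta} and Proposition \ref{prop:L4}.

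Let $F(v)=v^2/(1+v^2)$, a $1$-Lipschitz function, and let $P(Z)=\liminf_\ell\mu(F(\xi_\ell^Z))$. The function $P$ is Lipschitz on $\mf d$. If $P(Z)=0$, then $\xi^Z_\ell\to0$ in probability along a subsequence. By \eqref{eq:approx} the convergence also holds in $L^2$, so $Z\in\mf z_\tau$. No nonzero element of $\mf Q$ takes all its values in $\mf z_\tau$. Hence, by compactness, $\int_0^1P(W(\rho))\,d\rho\ge c_1>0$ on the unit sphere of $\mf Q$.

For bounded measurable $W:[0,1]\to\mf d$ put
\[
J_L(x,W)=\frac1L\int_0^LF\big(\xi_\ell^{W(s/L)}(xu_s)\big)\,ds .
\]
The norms $\|F(\Psi_\ell)\|_{(\ell)}$ are bounded and $\ell/L\to0$. So by \eqref{eq:mean} and \eqref{eq:approx}, for a fixed step function $W$ we have $J_L(x,W)\ge\int_0^1P(W)-o(1)$ with probability tending to one. Also
\[
|J_L(x,W)-J_L(x,W')|\le Q_L(x)\sup\|W-W'\|,
\]
where $Q_L$ does not depend on $W,W'$ and $\|Q_L\|_1\le C$. Thus $Q_L\le C$ on a set of measure $0.95$. Approximating the unit sphere of $\mf Q$ by finitely many step functions, we find for large $L$ a set of measure $0.9$ on which $J_L(x,W)\ge c_1/2$ for all unit $W\in\mf Q$. The statement follows with $c_0=c_1/4$.
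\end{proof}

\subsection{Slowly Varying Integrands}

Say that $f\in\mc C$ has \emph{type} $\beta$ if $\|I_LDf\|_2\le C_D(1+L)^\beta$ for every $D$ in the enveloping algebra of $\mf n$.

\begin{lemma}\label{lem:types}
\begin{enumerate}[(a)]
\item Every $f\in\mc C$ of mean zero has type $1-\kappa/2$.
\item If $Z\in\mf d$ and $f\in\mc C$, then $Zf$ has type $1/2$.
\item If $Z\in\mf c$, then $Z\tau$ has type $\beta(Z)+\epsilon$ for every $\epsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:mean}. Part (b) follows from \eqref{eq:variance}, since $\mf d$ is an ideal of $\mf n$. For (c), suppose $\|I_Lf\|_2=O(L^\beta)$ and let $Y\in\mf n$. On $[-1,1]$, the $L^2$-valued function $t\mapsto I_L(\pi(\exp tY)f)$ is $O(L^\beta)$ by \eqref{eq:commute}, and its $k$th derivative is $O_k(L)$. The Landau--Kolmogorov inequality gives $\|I_LYf\|_2=O(L^{\beta+1/k})$ for every $k$. Now iterate.
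\end{proof}

A \emph{family of type} $\beta$ is a finite sum $f_\omega=\sum c_j(\omega)\pi(n_j(\omega))f_j$. Here $\omega$ ranges over a neighborhood of a compact box $B$ in a Euclidean space, the $f_j$ have type $\beta$, the $c_j$ are smooth functions, and the $n_j$ are smooth maps to the connected group with Lie algebra $\mf n$. Partial derivatives in $\omega$ of such a family are again families of type $\beta$.

\begin{lemma}\label{lem:slow}
Given a family of type $\beta$, there are functions $f_s^*$ with $\|f^*_s\|_2\le C(1+s)^\beta$ such that
\[
\Big|\int_0^sw(r)f_{\omega(r)}(xu_r)\,dr\Big|\le f_s^*(x)\sup_{[0,s]}|w|
\]
for all $x$, all $s>0$, and all polynomials $w:[0,s]\to\R$ and $\omega:[0,s]\to B$ of degree at most $2d$.
\end{lemma}

\begin{proof}
Put $\Psi(r,\omega)=I_rf_\omega(x)$ and $M_r(x)=\sup_B(|\Psi|+|\nabla_\omega\Psi|)$. By \eqref{eq:commute} and the Sobolev embedding on $B$, $\|M_r\|_2\le C(1+r)^\beta$. The integral in the statement equals
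\[
w(s)\Psi(s,\omega(s))-\int_0^s\big(w'\Psi+w\,\nabla_\omega\Psi\cdot\omega'\big)\,dr .
\]
Since $|w'|\le C\sup|w|/s$ and $|\omega'|\le C/s$, we can take $f_s^*=C(M_s+s^{-1}\int_0^sM_r\,dr)$.
\end{proof}

\section{Upper Bounds for Slow Entropy}\label{sec:upper}

\begin{proposition}\label{prop:upper}
$h_m(\varphi^\tau)\le R+\Lambda_\tau(\mf c)$ and $\htop(\varphi^\tau)\le R+d-3$.
\end{proposition}

\begin{proof}
Fix $\eta>0$ and put $L=T/\inf\tau$. Let $Z\in\mf P$ with $\|Z\|\le CL^{-\eta}$, let $y=x\exp X_L(Z)$, and put $D(s)=I_s\tau(y)-I_s\tau(x)$. For $0\le s\le L$, \eqref{eq:shear} gives
\begin{equation}\label{eq:lag}
D(s)=\int_0^s\big[\tau(xu_r\exp Z(r/L))-\tau(xu_r)\big]\,dr+O(L^{-\eta}).
\end{equation}
If $t=I_s\tau(x)$, then $\varphi^\tau_tx=xu_s$ and $\varphi^\tau_{t+D(s)}y=yu_s$. Hence
\begin{equation}\label{eq:lagdist}
\dist(\varphi_t^\tau x,\varphi_t^\tau y)\le C|D(s)|+CL^{-\eta}.
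\end{equation}

Choose bases $(Z_{k,i})_i$ of the $\mf c_k$ realizing $\Lambda_\tau(\mf c)$. Let $\mc B$ be the box of all $Z=\sum z_{k,i}\rho^kZ_{k,i}$ with $|z_{k,i}|\le L^{-\beta(Z_{k,i})-\eta}$. The integral in \eqref{eq:lag} equals
\[
\sum_{k,i}z_{k,i}\int_0^1\!\!\int_0^s(r/L)^k\,(Z_{k,i}\tau)\big(xu_r\exp(vZ(r/L))\big)\,dr\,dv .
\]
By Lemmas \ref{lem:types}(c) and \ref{lem:slow}, for each $s\le L$ the function $x\mapsto\sup_{Z\in\mc B}|D(s)|$ has $L^2$ norm at most $CL^{-\eta/2}$. By \eqref{eq:lagdist}, $\sup_{Z\in\mc B}\bar d_T(x,y)\to0$ in probability.

So, given $\epsilon$, for large $T$ there is a set of $\mu_\tau$-measure more than $1-\epsilon$, inside a compact set independent of $T$, such that the $\bar d_T$-ball of radius $\epsilon$ about each of its points $x$ contains $x\exp X_L(\mc B)$. These balls have measure at least $cL^{-R-\Lambda_\tau(\mf c)-d\eta}$. Taking a maximal $2\epsilon$-separated subset gives $N(T,2\epsilon)\le CT^{R+\Lambda_\tau(\mf c)+d\eta}$. This proves the first bound.

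For the second, take $Z=Z'+pU$, where $Z'\in\mf P_{\mf w}$ has norm at most $L^{-1-\eta}$ and $p$ is a quadratic polynomial of norm at most $L^{-\eta}$. Deleting $Z'$ changes \eqref{eq:lag} by $O(L^{-\eta})$, and the substitution $r'=r+p(r/L)$ then shows that $D(s)=O(L^{-\eta})$ for all $x$ and $s\le L$. So the Bowen balls centered in a given compact set have measure at least $cL^{-R-(d-3)-d\eta}$, and we conclude in the same way.
\end{proof}

\section{Hamming Ball Estimates}\label{sec:lower}

In this section we prove the following bound. Multiplying $\tau$ by a constant, we assume $\mu(\tau)=1$.

\begin{proposition}\label{prop:lower}
$h_m(\varphi^\tau)\ge R+\Lambda_\tau(\mf d)$.
\end{proposition}

We first show that $\bar d_T$-close orbits shadow each other, up to reparametrization, along a single pair of lifts to $G$. The argument is a variant of Ratner's basic lemma \cite{Ra}; related statements appear in \cite{KVW2,AFR,LW}. We then use Section \ref{sec:integrals} to restrict the relative position of the lifts.

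\subsection{Stabilizers of Typical Points}

For $w\in G$ put $\Delta(w)=\|\operatorname{pr}_{\mf w}\Ad(w)|_{\mf s}\|$ if $\mf w\ne0$, where $\operatorname{pr}_{\mf w}$ is the projection along $\mf s$. If $\mf w=0$, put $\Delta(w)=\|\Ad(w)-\mathrm{id}\|$.

\begin{lemma}\label{lem:closing}
There is $\eta_0>0$ such that for almost every $z$ and all large dyadic $\ell$, the point $zb_\ell$ is fixed by no $w\ne e$ with $\|\Ad w\|\le\ell^{\eta_0}$ and $\Delta(w)\le\ell^{-\kappa/10}$.
\end{lemma}

\begin{proof}
By the Borel--Cantelli lemma, it suffices to show that the points $z$ fixed by such a $w$ have measure $O(\ell^{-c})$. Apply \eqref{eq:mean}, at scale $1$, to a bump function. We get a compact set $\mc K\subset G$ such that, outside a set of measure $O(\ell^{-\kappa\eta_0})$, we have $zu_j=\Gamma g$ for some integer $0\le j\le\ell^{\eta_0}$ and some $g\in\mc K$. Then $\gamma=gu_{-j}wu_jg^{-1}$ lies in $\Gamma\setminus\{e\}$, and
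\begin{equation}\label{eq:gamma}
\|\Ad\gamma\|\le C\ell^{C\eta_0},\qquad\Delta(g^{-1}\gamma g)\le C\ell^{C\eta_0-\kappa/10}.
\end{equation}
By discreteness, $\|\Ad\gamma-\mathrm{id}\|\ge c$. If $\mf w=0$, this is a contradiction for small $\eta_0$.

Suppose $\mf w\neq0$. For $A\in\operatorname{End}(\mf g)$ put $F_A(g)=\operatorname{pr}_{\mf w}\Ad(g^{-1})A\Ad(g)|_{\mf s}$, and fix a Euclidean norm on the finite-dimensional space of these functions. The $A\in\Ad(G)$ with $F_A=0$ form a closed normal subgroup which normalizes $\mf s$. If it were nontrivial, some simple ideal $\mf h$ would satisfy $0\neq[\mf h,U]\subset[\mf h,\mf s]\subset\mf h\cap\mf s$. This forces $\mf s=\mf h=\mf g$, which is excluded. So $F_A\ne0$ for $A\in\Ad(G)\setminus\{\mathrm{id}\}$.

Since $\Ad(G)$ is closed and semialgebraic, the minimum of $\|F_A\|$ over $A\in\Ad(G)$ with $\|A-\mathrm{id}\|\ge c$ and $\|A\|\le t$ is a positive semialgebraic function of $t$. Therefore $\|F_{\Ad\gamma}\|\ge c\|\Ad\gamma\|^{-C}$. In a finite-dimensional space of analytic functions on $G$ there is a uniform bound $\operatorname{vol}\{g\in\mc K:|F(g)|\le t\|F\|\}\le Ct^c$; see \cite[\S3]{KM}. There are at most $C\ell^{C\eta_0}$ pairs $(j,\gamma)$. So the points satisfying \eqref{eq:gamma} have measure at most $C\ell^{C\eta_0-c}$, and we take $\eta_0$ small.
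\end{proof}

\subsection{Shadowing along a Single Lift}

For $\zeta=(X,\lambda,v)\in\mf w\times\R^2$ put $|\zeta|^2=\|X\|^2+(\lambda-1)^2+v^2$ and
\[
\Sigma(\zeta)=\exp(X)\begin{pmatrix}\lambda&0\\v&\lambda^{-1}\end{pmatrix},\quad
\mc A_r\zeta=(\Ad(u_{-r})X,\lambda-rv,v),\quad
q_\zeta(r)=\frac r{\lambda(\lambda-rv)} .
\]
The map $(\zeta,t)\mapsto\Sigma(\zeta)u_t$ is a chart near $e$, the maps $\mc A_r$ preserve volume, and $|\mc A_r\zeta|^2$ is a polynomial in $r$. Matrix multiplication gives
\begin{equation}\label{eq:holonomy}
\Sigma(\zeta)u_{q_\zeta(r)}=u_r\Sigma(\mc A_r\zeta),\qquad q_\zeta'(r)=(\lambda-rv)^{-2}.
\end{equation}
Put $L=T/\sup\tau$. Given $x,y\in M$, define the increasing bi-Lipschitz function $\theta$ by $I_{\theta(s)}\tau(y)=I_s\tau(x)$.

\begin{proposition}\label{prop:lift}
For every $\delta\in(0,\frac12)$ there are $\epsilon>0$ and, for large $T$, sets $M_T$ with $\mu(M_T)\ge0.9$ with the following property. If $x,y\in M_T$ and $\bar d_T(x,y)<\epsilon$, there are $\zeta$, a number $q_0$ and a set $E\subset[0,L]$ with $|E|\ge(1-\delta)L$ such that
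\[
yu_{q_0}=x\Sigma(\zeta),\qquad|\mc A_r\zeta|\le\delta\ \text{ for }r\in[0,L],\qquad|\theta(s)-q_0-q_\zeta(s)|\le\delta\ \text{ for }s\in E .
\]
\end{proposition}

\begin{proof}
Fix small constants $\delta_0,\eta>0$ depending only on $G$, $\Gamma$ and $U$. Apply \eqref{eq:mean} and the Borel--Cantelli lemma along $r=n^{4/\kappa}$, and interpolate between these times. For almost every $z$ we get $|I_r\tau(z)-r|\le C_z(1+r)^{1-\kappa/4}$ for all $r\ge0$. Choose a compact set $\Omega$ of measure close to $1$ on which $C_z$ is bounded and Lemma \ref{lem:closing} holds for all dyadic $\ell\ge\ell_0$. We enlarge the dyadic number $\ell_0$ as needed below, and then choose $\delta_1>0$ small in terms of $\Omega$, $\ell_0$ and $\delta$.

Let $E^*$ be the set of $s\in[0,L]$ for which $xu_s$ and $yu_{\theta(s)}$ lie in $\Omega$ and
\[
yu_{\theta(s)}=xu_sg_s,\qquad g_s=\Sigma(\zeta_s)u_{t_s},\qquad \zeta_s=(X_s,\lambda_s,v_s),\qquad|\zeta_s|,|t_s|\le\delta_1 .
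\]
Let $M_T$ consist of the points whose $\varphi^\tau$-orbit up to time $T$ spends time at most $\delta L\inf\tau/8$ outside $\Omega$. If $\Omega$ is large and $\epsilon$ is small, then $\mu(M_T)\ge0.9$ and $|E^*|\ge(1-\delta/2)L$. For $s,s'\in E^*$,
\begin{equation}\label{eq:thetadev}
|\theta(s')-\theta(s)-(s'-s)|\le C_\Omega(1+|s'-s|)^{1-\kappa/4}.
\end{equation}

Put $\delta(\ell)=\delta_0$ if $\mf w\ne0$, and $\delta(\ell)=\ell^{-\kappa/8}$ if $\mf w=0$. For $s\in E^*$ let $\ell(s)$ be the supremum of the dyadic $\ell$ such that $|\mc A_r\zeta_s|\le\delta(\ell)$ for $|r|\le\ell$. For small $\delta_1$ we have $\ell(s)\ge\ell_0$. Call $s$ and $s'$ \emph{linked} if
\[
\zeta_{s'}=\mc A_{s'-s}\zeta_s,\qquad(\theta(s')-t_{s'})-(\theta(s)-t_s)=\frac{s'-s}{\lambda_s\lambda_{s'}} .
\]

\emph{Step 1. If $\ell\ge\ell_0$ is dyadic, $\ell(s),\ell(s')\ge\ell$ and $|s'-s|\le\ell^{1+\eta}$, then $s$ and $s'$ are linked.}

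Put $r=s'-s$ and $r'=\theta(s')-\theta(s)$. The element $w=u_rg_{s'}u_{-r'}g_s^{-1}$ fixes $xu_s$. Write $\hat g=b_\ell^{-1}gb_\ell$ and $\hat X=\Ad(b_\ell^{-1})X$. Then
\[
\hat w=u_{r/\ell}\,\hat g_{s'}\,u_{-r'/\ell}\,\hat g_s^{-1}
\]
fixes $xu_sb_\ell$. By \eqref{eq:shear}, the coefficient of $Y_{i,j}$ in $X_s$ is $O(\delta_0\ell^{-j})$, so in $\hat X_s$ it is $O(\delta_0\ell^{-m_i/2})$. Thus $\hat X_s$ is within $O(\ell^{-1/2})$ of a vector of norm $O(\delta_0)$ commuting with $\mf s$. Also $|v_s|\le2\delta(\ell)/\ell$, so the remaining factors of $\hat g_s$ are bounded elements of $S$. The same holds for $s'$. Hence $\|\Ad\hat w\|\le C\ell^{C\eta}$, and if $\mf w\ne0$ then $\Delta(\hat w)\le C\ell^{C\eta-1/2}$. If $\mf w=0$, then $\hat g_s$ and $\hat g_{s'}$ are within $O(\ell^{-\kappa/8})$ of $e$, and \eqref{eq:thetadev} gives $\Delta(\hat w)\le C_\Omega\ell^{C\eta-\kappa/8}$. In both cases Lemma \ref{lem:closing} gives $w=e$.

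It follows that $\exp(\hat X_{s'})S=\exp(\Ad(u_{-r/\ell})\hat X_s)S$. Both exponents are vectors in $\mf w$ of norm $O(\delta_0)$, so they are equal. That is, $X_{s'}=\Ad(u_{-r})X_s$. What remains of $w=e$ is the identity
\[
u_{-r}\begin{pmatrix}\lambda_s&0\\v_s&\lambda_s^{-1}\end{pmatrix}u_{r'+t_s-t_{s'}}=\pm\begin{pmatrix}\lambda_{s'}&0\\v_{s'}&\lambda_{s'}^{-1}\end{pmatrix}
\]
in $SL(2,\R)$. It says that $(\lambda_s-rv_s,v_s)=\pm(\lambda_{s'},v_{s'})$ and $r'+t_s-t_{s'}=\pm r/(\lambda_s\lambda_{s'})$. The minus sign would force $|r|\ge1/\delta_1$ and give $r$ and $r'$ opposite signs, which is impossible. This proves Step 1.

\emph{Step 2. In an interval of length $\ell^{1+\eta}$, the $s\in E^*$ with $\ell(s)=\ell$ have measure at most $C\ell$, where $C$ depends only on $d$.}

These times are pairwise linked, so $\zeta_s=\mc A_s\zeta$ for a single $\zeta$. If $\mf w\ne0$, each of them is within $2\ell$ of a root of the nonconstant polynomial $|\mc A_r\zeta|^2-\delta_0^2$, and we are done.

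If $\mf w=0$, suppose that three of these times $s_1,s_2,s_3$ are at mutual distances at least $\ell$. Being linked, they satisfy $\lambda_{s_i}\lambda_{s_j}=1+O_\Omega(\ell^{-\kappa/4})$ for $i\ne j$, by \eqref{eq:thetadev}. So $\lambda_{s_i}=1+O_\Omega(\ell^{-\kappa/4})$ for each $i$, and then $v_{s_1}=O_\Omega(\ell^{-1-\kappa/4})$. For large $\ell_0$ this gives $\ell(s_1)\ge2\ell$, a contradiction. So the measure is at most $4\ell$.

\emph{Step 3.} Let $\ell_1$ be the least dyadic number with $\ell_1^{1+\eta}\ge L$, and let $E=\{s\in E^*:\ell(s)\ge\ell_1\}$. Summing Step 2 over dyadic $\ell$,
\[
|E^*\setminus E|\le\sum_{\ell_0\le\ell<\ell_1}CL\ell^{-\eta}\le\delta L/2
\]
for large $\ell_0$. By Step 1 all elements of $E$ are linked. Fix $s_0\in E$ and put $\zeta=\mc A_{-s_0}\zeta_{s_0}$. Then $|\mc A_r\zeta|\le\delta_1$ on $E$, so $|\mc A_r\zeta|\le C\delta_1\le\delta$ on $[0,L]$ by the Remez inequality. The other two assertions follow from \eqref{eq:holonomy}, with $q_0=\theta(s_0)-t_{s_0}-q_\zeta(s_0)$.
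\end{proof}

\subsection{The Measure of a Ball}

Let $\zeta=(X,\lambda,v)$ be as in Proposition \ref{prop:lift}. We describe it by the polynomial $Z\in\mf P_{\mf w}$ with $X=X_L(Z)$ and the affine function $\lambda(\rho)=\lambda-\rho Lv$. Then $\|Z\|\le\delta$, $\|\lambda(\cdot)-1\|\le\delta$ and $v=O(1/L)$. The Jacobian of the map $(Z,\lambda(\cdot))\mapsto\zeta$ is proportional to $L^{-(R-3)-1}=L^{2-R}$.

For a vector $Z\in\mf c$ and a number $\lambda>0$ put $\tau_{Z,\lambda}=\lambda^{-2}\pi(\exp(Z)a_{\log\lambda})\tau$. For a pair of polynomials as above put
\[
D_{Z,\lambda}(s)=\int_0^s\big(\tau_{Z(r/L),\lambda(r/L)}-\tau\big)(xu_r)\,dr .
\]
By \eqref{eq:holonomy} and \eqref{eq:shear}, $D_{Z,\lambda}(s)=I_{q_\zeta(s)}\tau(yu_{q_0})-I_s\tau(x)+O(1)$. For $s\in E$ this is $-I_{q_0}\tau(y)+O(1)$, by the definition of $\theta$. Let $C_1$ bound the last error; it does not depend on $\delta$.

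Call a pair of polynomials $(Z,\lambda)$ \emph{admissible} for $x$ if $\|Z\|\le\delta$, $\|\lambda-1\|\le\delta$, and $D_{Z,\lambda}$ is within $C_1$ of a constant on a subset of $[0,L]$ of measure at least $(1-\delta)L$. The admissible pairs form a closed set, which contains every pair produced by Proposition \ref{prop:lift}.

\begin{lemma}\label{lem:admissible}
Put $\ell=L/\log L$. If $\delta$ is small enough, then for large $L$ the following holds for all $x$ in a set of measure at least $0.8$. If $(Z_1,\lambda_1)$ and $(Z_2,\lambda_2)$ are admissible for $x$ and $W=Z_1-Z_2\in\mf Q$, then
\[
\|W\|\le C\ell^{-1/2},\qquad\|\lambda_1-\lambda_2\|\le C\ell^{-1}.
\]
\end{lemma}

\begin{proof}
Let $n=\exp(Z)a_{\log\lambda}$. For $Y\in\mf d$ we have
\[
\partial_\lambda\tau_{Z,\lambda}=-2\lambda^{-3}+\lambda^{-3}\pi(n)(H-2)(\tau-1),\qquad
\partial_Y\tau_{Z,\lambda}=\lambda^{-2}\pi(n)(Y'\tau),
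\]
where $Y'=\Ad(a_{-\log\lambda})\int_0^1e^{-t\ad_Z}Y\,dt$ lies in $\mf d$. By Lemma \ref{lem:types}, $\partial_\lambda\tau_{Z,\lambda}+2\lambda^{-3}$ is a family of type $1-\kappa/2$, and $\partial_Y\tau_{Z,\lambda}$ is a family of type $1/2$ which equals $Y\tau$ at $(0,1)$. We use these families on a fixed box, independent of $\delta$. Put $\nu=\|\lambda_1-\lambda_2\|$ and
\[
D_1=D_{Z_1,\lambda_1}-D_{Z_1,\lambda_2},\qquad D_2=D_{Z_1,\lambda_2}-D_{Z_2,\lambda_2},\qquad
J(s)=\int_0^s(\lambda_1^{-2}-\lambda_2^{-2})(r/L)\,dr .
\]
Integrate the two derivatives along the segments joining $\lambda_2$ to $\lambda_1$ and $Z_2$ to $Z_1$. Lemma \ref{lem:slow} gives
\begin{align}
|D_1(s)-J(s)|&\le Q(x,s)\,\nu L^{1-\kappa/2},\label{eq:a}\\
|D_2(s)|&\le Q(x,s)\,\|W\|\sqrt L,\label{eq:b}\\
|D_2(s+\ell)-D_2(s)-I_\ell(W(s/L)\tau)(xu_s)|&\le Q(x,s)\,(\delta+\ell/L)\|W\|\sqrt\ell,\label{eq:c}
\end{align}
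the last for $s\le L-\ell$. Here $\|Q(\cdot,s)\|_2\le C$, and $Q$ depends neither on $\delta$ nor on the two pairs. To obtain \eqref{eq:c}, write the integrand as
\[
\big(\partial_{W(\rho)}\tau_{Z,\lambda}-W(\rho)\tau\big)+\big(W(\rho)-W(s/L)\big)\tau .
\]
By Taylor's formula at $(0,1)$, the first term is an average of families of type $1/2$ with polynomial weights of size $O(\delta\|W\|)$. The second has weights of size $O(\|W\|\ell/L)$. Now apply Lemma \ref{lem:slow} at the point $xu_s$, with length $\ell$.

Let $c_0$ be as in Proposition \ref{prop:nonconc}. By Chebyshev's inequality there is $A$, independent of $\delta$, such that for $x$ in a set of measure $0.9$ we have $Q(x,s)\le A$ outside a set of $s$ of measure $c_0L/4$. Take such an $x$ which also satisfies Proposition \ref{prop:nonconc}, and let $\delta\le c_0/(20+4A)$.

By admissibility, $D_1+D_2$ is within $2C_1$ of a constant $J_0$ on a set $E'$ of measure at least $(1-2\delta)L$. By \eqref{eq:a} and \eqref{eq:b},
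\[
|J-J_0|\le B:=2C_1+A\nu L^{1-\kappa/2}+A\|W\|\sqrt L
\]
on a set of measure at least $L/2$. The function $(J(s)-J_0)\lambda_1(s/L)\lambda_2(s/L)$ is a polynomial of degree at most $2$. So $|J'|\le CB/L$ on $[0,L]$, which means $\nu\le CB/L$. For large $L$ this gives
\begin{equation}\label{eq:nu}
\nu\le C\big(L^{-1}+\|W\|L^{-1/2}\big).
\end{equation}

Since $c_0L>4\delta L+\ell+c_0L/4$, there is an $s$ in the set of Proposition \ref{prop:nonconc} with $s,s+\ell\in E'$ and $Q(x,s)\le A$. Using \eqref{eq:c} and the trivial bound $|D_1'|\le C\nu$, we get
\[
c_0\|W\|\sqrt\ell\le4C_1+C\nu\ell+A(\delta+\ell/L)\|W\|\sqrt\ell .
\]
By \eqref{eq:nu}, and since $A\delta\le c_0/4$ and $\ell/L\to0$, the right side is at most $C+\frac12c_0\|W\|\sqrt\ell$ for large $L$. Hence $\|W\|\le C\ell^{-1/2}$, and \eqref{eq:nu} gives $\nu\le C/\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
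Take $\delta$ from Lemma \ref{lem:admissible}, and then $\epsilon$ and $M_T$ from Proposition \ref{prop:lift}. Let $M_T'$ be the set of points of $M_T$ satisfying Lemma \ref{lem:admissible}, so that $\mu(M_T')\ge0.7$. Fix $x\in M'_T$, and let $\mc Z$ be the set of $\zeta$ corresponding to admissible pairs. By Lemma \ref{lem:admissible}, Fubini's theorem and \eqref{eq:dimQ},
\[
\operatorname{vol}\mc Z\le CL^{2-R}\,\ell^{-2-\dim\mf Q/2}\le CL^{-R-\Lambda_\tau(\mf d)}(\log L)^C .
\]
Let $B=\{y\in M_T':\bar d_T(x,y)<\epsilon\}$ and $t(s)=I_s\tau(x)$. By Proposition \ref{prop:lift} and \eqref{eq:holonomy}, each $y\in B$ satisfies
\[
\varphi^\tau_{t(s)}y\in xu_s\,\Sigma(\mc A_s\mc Z)\,u_{[-1,1]}
\]
for at least half of the $s\in[0,L]$. The sets $\mc A_s\mc Z$ lie in a fixed compact subset of $\{\lambda>0\}$, so the set on the right has measure at most $C\operatorname{vol}\mc Z$. Integrating over $s$ and using the invariance of $\mu_\tau$, we get $\mu_\tau(B)\le C\operatorname{vol}\mc Z$.

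Thus every $\bar d_T$-ball of radius $\epsilon/2$ meets $M_T'$ in measure at most $CL^{-R-\Lambda_\tau(\mf d)}(\log L)^C$. For small $\epsilon'$ and all large $T$ we conclude that $N(T,\epsilon')\ge cT^{R+\Lambda_\tau(\mf d)}(\log T)^{-C}$. Lemma \ref{lem:meanmetric} finishes the proof.
\end{proof}

\section{Computation of Slow Entropy}\label{sec:compute}

\subsection{Proof of Theorem \ref{thm:general}}

The inequalities follow from Lemma \ref{lem:meanmetric} and Propositions \ref{prop:upper} and \ref{prop:lower}, since $\mf c_2\subset\mf d$. The values of $\beta$ on $\mf c_2$ were found after \eqref{eq:variance}. If $\sigma(Z\tau)>0$ for some $Z\in\mf c_2$, each of $k=0,1,2$ contributes at least $1/2$ to $\Lambda_\tau(\mf c_2)$. The functions for which no such $Z$ exists form a closed subspace of $\mc C$, by \eqref{eq:variance}. It remains to show that this subspace is proper.

\begin{lemma}\label{lem:exist}
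If $\mf c_2\ne\R U$, then $\sigma(Zf)>0$ for some $Z\in\mf c_2$ and $f\in\mc C$.
\end{lemma}

\begin{proof}
Suppose not. Fix $Z\in\mf c_2\setminus\R U$ and $f\in\mc C$. Let $m$ be the spectral measure of $f$ for the $\R^2$-action generated by $U$ and $Z$, with dual variables $(\xi_1,\xi_2)$. With $p_\epsilon$ as in \eqref{eq:conj}, the vector $\Ad(p_\epsilon^{-1})Z$ lies in $\mf c\cap\mf g_{\ge2}=\mf c_2$. Our assumption then implies that
\[
\frac1L\Big\|\int_0^L\pi\big(\exp t(U+\epsilon Z)\big)Zf\,dt\Big\|_2^2=\int K_L(\xi_1+\epsilon\xi_2)\,\xi_2^2\,dm
\]
tends to $0$, boundedly in $|\epsilon|\le\epsilon_0$. Here $K_L(\xi)=L^{-1}|\int_0^Le^{it\xi}dt|^2$ is the Fej\'er kernel. Integrating in $\epsilon$ and using Fatou's lemma, we see that $m$ vanishes on the open cone $|\xi_1|<\epsilon_0|\xi_2|$. As $f$ is arbitrary, the spectrum of the action misses this cone.

On the other hand, for $\gamma\in\Gamma\setminus\{e\}$ the $g$ with $g^{-1}\gamma g\in\exp(\R U+\R Z)$ lie in a proper analytic subset of $G$, since abelian normal subgroups are central. So some point has trivial stabilizer for the action. Thin tubular neighborhoods of large discs in its orbit support approximate eigenfunctions of every frequency. Hence the spectrum is all of $\R^2$, a contradiction.
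\end{proof}

\subsection{Proof of Theorem \ref{thm:exact} Assuming (M)}\label{sec:dichotomy}

Under (M) we have $\mf d=\mf c$, so Propositions \ref{prop:upper} and \ref{prop:lower} give
\[
h_m(\varphi^\tau)=R+\Lambda_\tau(\mf c)=R+\tfrac12\Big(d-\sum_k\dim(\mf z_\tau\cap\mf c_k)\Big).
\]
For $Z\in\mf c$, $g\in Z\mc C$ and $Y\in\mf c_1\setminus\R U$, condition (M2) gives
\begin{equation}\label{eq:mixing}
\sigma(\pi(\exp sY)g-g)^2\longrightarrow2\sigma(g)^2\qquad(s\to\infty).
\end{equation}
The left side is at most $s^2\sigma(Yg)^2$, so $\sigma(Yg)=0$ implies $\sigma(g)=0$.

Suppose $\mf z_\tau$ contains some $Y\in\mf c_1\setminus\R U$. If $Z\in\mf c$ and $[Y,Z]\in\mf z_\tau$, then $YZ\tau=ZY\tau+[Y,Z]\tau$ has $\sigma(YZ\tau)=0$ by Lemma \ref{lem:types}(c), and so $Z\in\mf z_\tau$. Since $\ad_Y$ is nilpotent, $\mf z_\tau=\mf c$. Therefore, if $\mf z_\tau\ne\mf c$, then $\mf z_\tau\cap\mf c_1=\R U$ and $\sum_k\dim(\mf z_\tau\cap\mf c_k)=\dim\mf z_\tau+2$. This is the stated formula.

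It remains to prove genericity. The condition $\mf z_\tau=\R U$ is open by \eqref{eq:variance}. Let $\mf i$ be the space of $Z\in\mf c$ for which $Z\mc C$ is finite-dimensional modulo $\ker\sigma$. By \eqref{eq:commute} it is an ideal of $\mf n$. We claim that $\mf i=\R U$.

By Lemma \ref{lem:exist} some time change $\tau$ has $\mf z_\tau\ne\mf c$. For $Y\in\mf c_1\setminus\R U$ the function $g=Y\tau$ then has $\sigma(g)>0$. By \eqref{eq:mixing} its translates $\pi(\exp sY)g\in Y\mc C$ form a bounded set which is not precompact. So $\mf i\cap\mf c_1=\R U$, and hence $\mf i=\R U\oplus(\mf i\cap\mf g_0)$. Any $Z\in\mf i\cap\mf g_0$ commutes with $\mf s$, and $[Z,\mf c_1\cap\mf w]\subset\mf i\cap\mf c_1\cap\mf w=0$. So $Z$ centralizes every chain of positive depth, and thus every $\mf g_j$ with $j\ne0$. These spaces generate an ideal containing $U$, which is $\mf g$. Hence $Z=0$, proving the claim.

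By the claim and compactness, there is a finite-dimensional $\mc F\subset\mc C$ such that $Z\mc F$ has dimension at least $\dim\mf c$ modulo $\ker\sigma$ for every unit vector $Z\in\mf c\cap\mf w$. For any $\tau$, the pairs $(Z,f)$ with $Z$ such a unit vector, $f\in\mc F$ and $\sigma(Z(\tau+f))=0$ form an algebraic set of dimension less than $\dim\mc F$. So $\mf z_{\tau+f}=\R U$ for arbitrarily small $f\in\mc F$. \qed

\subsection{Verification of Condition (M)}\label{sec:verify}

\paragraph{Higher rank.}
If $\mf c_2=\R U$, then $\mf g_{\ge2}=\R U$ and $U$ is a highest root vector. So $\mf c_2\ne\R U$. Choose a Cartan decomposition $G=K\exp(\mf a^+)K$ with $H$ in the closed chamber $\mf a^+$. Oh's theorem \cite{Oh}, summed over $K$-types, says the following. If $\mc S$ is a strongly orthogonal set of positive non-multipliable restricted roots and $g\in\mc C$ has mean zero, then
\begin{equation}\label{eq:Oh}
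|\inner{\pi(k\exp(A)k')g}{g}|\le C_\epsilon\|g\|_{C^N}^2\prod_{\alpha\in\mc S}e^{-(1/2-\epsilon)\alpha(A)}\qquad(A\in\mf a^+,\ k,k'\in K).
\end{equation}

Let $\alpha_1,\alpha_2,\dots$ be Kostant's cascade \cite{Ko} in the system of non-multipliable roots. It is a strongly orthogonal set of positive roots, $\alpha_1$ is the highest root, and the product of the corresponding reflections is the longest element $w_0$ of the Weyl group. We claim that $\sum\alpha_i(H)\ge4$.

Since $H$ is conjugate to $-H$, we have $w_0H=-H$, and so $H=\frac12\sum\alpha_i(H)\alpha_i^\vee$. The $\alpha_i(H)$ are nonnegative integers and $\alpha_1(H)\ge2$. If their sum is $2$, then $H=\alpha_1^\vee$ and $\mf g_2$ is the highest root space, which is excluded. If the sum is $3$, then $H=\alpha_1^\vee+\frac12\alpha_i^\vee$ for some $i$, and every root is even on $\alpha_i^\vee$. In an irreducible reduced system of rank at least $2$ this happens only for the short roots of $B_n$. The cascade of $B_n$ contains a short root only for odd $n$, and then $H=(1,1,0,\dots,0,1)$, which is dominant only for $n=3$. In that case $\mf g$ is $\mf{so}(3,q)$ or $\mf{so}(7,\mathbb C)$, and $U$ has rank $3$ in the standard representation. But elements of an orthogonal Lie algebra have even rank. This proves the claim.

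Let $\varpi=\sum w\alpha_i$ be the dominant Weyl conjugate of $\sum\alpha_i$, so that $\varpi(H)\ge\sum\alpha_i(H)\ge4$. Each $w\alpha_i$ has positive inner product with $\varpi$, so it is a positive root. Let $\Pi$ be a finite-dimensional representation of $G$ with highest restricted weight $j\varpi$, for some integer $j\ge1$. Then \eqref{eq:Oh} gives
\begin{equation}\label{eq:Pi}
|\inner{\pi(h)g}{g}|\le C_\epsilon\|g\|^2_{C^N}\|\Pi(h)\|^{-(1/2-\epsilon)/j}\qquad(h\in G).
\end{equation}
The polynomial $\Pi(u_t)$ has degree $D=j\varpi(H)\ge4j$, which proves (M1).

For $Y\in\mf c_1\setminus\R U$ put $P_s(t)=\Pi(u_t\exp sY)$. The logarithm is a polynomial map on unipotent matrices, so $m_s=\inf_t\|P_s(t)\|\to\infty$ as $|s|\to\infty$. The coefficient of $t^D$ in $P_s$ is a nowhere vanishing polynomial in $s$, so its norm is bounded below. Factoring a suitable matrix entry gives $\|P_s(t)\|\ge c\min_i|t-t_i|^D$, for real numbers $t_1,\dots,t_D$ depending on $s$. By \eqref{eq:Pi} with $\epsilon=1/8$,
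\[
\int|\inner{\pi(u_t\exp sY)g}{g}|\,dt\le C\int\max\{m_s,|t|^D\}^{-3/(8j)}\,dt\longrightarrow0 .
\]
This proves (M2). Note that in this case both estimates hold for every $g\in\mc C$ of mean zero.

\paragraph{The case $\mf{so}(n,1)$, $n\ge3$.}
Here $\mf g=\mf g_{-2}\oplus\mf m\oplus\R H\oplus\mf g_2$ with $\mf m=\mf{so}(n-1)$. Moreover $\mf c_1=\mf c_2=\mf g_2$ has dimension $n-1\ge2$, and $\mf c\subset\mf m\oplus\mf g_2$. Below, constants are bounded by products of $C^N$ norms of the functions involved. We first show that for $J\in\mf m$ and $b\ge0$,
\begin{equation}\label{eq:rotation}
k(b):=\inner{\pi(a_b)Jf}{f'}=O\big((1+b)e^{-2b}\big).
\end{equation}
By linearity we may assume that $J$ is an elementary rotation. Then $H$ and $J$ span a Cartan subalgebra of a copy of $\mf{so}(3,1)=\mf{sl}(2,\mathbb C)$. Its complexification is spanned by two commuting triples $(U^\pm,H^\pm,V^\pm)$, with $H=H^++H^-$ and $J$ proportional to $H^+-H^-$. The difference of their Casimir operators is
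\[
(H+2)(H^+-H^-)+4(V^+U^+-V^-U^-).
\]
By the classification of the unitary dual of $SL(2,\mathbb C)$ \cite[Chapter XVI]{Kn}, $L^2(M)$ is the sum of a tempered representation and an integral of complementary series and trivial representations. On the first summand \eqref{eq:rotation} follows from \cite{CHH}. On the second the two Casimir operators agree. Since $\pi(a_b)V^\pm=e^{-2b}V^\pm\pi(a_b)$, we get $k'+2k=O(e^{-2b})$ there, and \eqref{eq:rotation} follows.

The same bound holds for $\inner{\pi(a_b)Jf}{f'}$ with $J\in\mf m+\mf g_{-2}$, and for $\inner{\pi(a_b)f}{Jf'}$ with $J\in\mf m+\mf g_2$, by moving the derivative to the other side. For $t\ge1$ write $u_t=k_1a_bk_2$ with $k_i\in SO(2)\subset S$ and $e^b\asymp t$, where $k_1$ is within $O(1/t)$ of the identity and $k_2$ is within $O(1/t)$ of a rotation by a right angle. For $Z\in\mf m+\mf g_2$, the vector $\Ad(k_2)Z$ is within $O(1/t)$ of $\mf m+\mf g_{-2}$, and $\Ad(k_1^{-1})Z$ is within $O(1/t)$ of $\mf m+\mf g_2$. Hence $\inner{\pi(u_t)Zf}{Zf}=O(t^{-2+\epsilon})$. Since $\exp\mf m$ is transitive on the rays of $\mf g_2$,
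\[
\inner{\pi(\exp Y)Zf}{Zf}=O\big((1+\|Y\|)^{-2+\epsilon}\big)\qquad(Y\in\mf g_2).
\]
This gives (M1) and (M2), and completes the proof of Theorem \ref{thm:exact}.

\subsection{Proof of Corollary \ref{cor:examples}}

In (i) we have $R=d=3$, and Theorem \ref{thm:general} applies. In (ii) we have $R=d=6$ and $\dim\mf c=2$, and Theorem \ref{thm:exact} applies.

In (iii), the highest root vectors are the nilpotent matrices of rank one, so Theorem \ref{thm:exact} applies. The cascade consists of the roots $e_i-e_{n+1-i}$. So $\sum\alpha_i(H)$ is the sum of the absolute values of the eigenvalues of $H$, which is at least $2\operatorname{rank}U\ge6$. By \eqref{eq:Pi} the correlations of $g=\tau-\mu(\tau)$ are $O(|t|^{-3+\epsilon})$, and $\|I_Lg\|_2^2=\sigma(g)^2L+O(1)$.

If $h_m(\varphi^\tau)=R$, then $\mf z_\tau=\mf c$. Since \eqref{eq:mixing} holds for $g$, we get $\sigma(g)=0$, so $g$ is an $L^2$ coboundary. Conversely, if $\tau$ is measurably cohomologous to a constant, then $\varphi^\tau$ is isomorphic to a constant time change, and $h_m(\varphi^\tau)=R$. For a single Jordan block the depths are $2,4,\dots,2n-2$. So $R=\frac16n(n-1)(4n+1)$ and $\mf c=\mf c_1$, and the last formula follows. \qed

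\subsection{Proof of Proposition \ref{prop:failure}}

There are $4$ chains of depth $2$ and $4(n-4)$ of depth $1$, and the rest have depth $0$. So $R=4n-4$, and by Theorem \ref{thm:exact} every time change has $h_m\le4n-4+\frac12(n^2-4)$. For $n\ge8$ this is less than $n^2-4=d-3$. We construct $\tau$ with $\htop(\varphi^\tau)\ge d-3$.

The point $x_0=\Gamma$ has period $1$ under $u_r$. Let $z_1,z_2,\dots$ be the coordinates on $\mf c\cap\mf w$ in the basis $Y_{i,0}$, numbered so that $m_1\ge1$. The map $(r,Z)\mapsto x_0u_r\exp Z$ embeds the product of $\R/\Z$ with a small ball of $\mf c\cap\mf w$. Choose a time change $\frac12\le\tau\le2$ such that, for small $Z$,
\[
\tau(x_0u_r\exp Z)=F(Z):=1+z_1+\sum_{i\ge2}z_1^{3i}z_i .
\]
Fix a small $\epsilon>0$ and let $Z^0(\rho)=\epsilon\rho Y_{1,0}\in\mf P_{\mf w}$. The derivative of $Z\mapsto F\circ Z$ at $Z^0$ sends $W=\sum W_iY_{i,0}$ to $W_1+\sum_{i\ge2}(\epsilon\rho)^{3i}W_i$. It is injective, because $\deg W_i\le2$. So on a small ball $\mc O\subset\mf P_{\mf w}$ about $Z^0$, the map sending $Z$ to the function $\rho\mapsto\int_0^\rho F\circ Z$ is bi-Lipschitz into $C[0,1]$.

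For $Z\in\mc O$ put $y_Z=x_0\exp X_L(Z)$. These points lie in a fixed compact set, and by \eqref{eq:shear},
\[
I_s\tau(y_Z)=L\int_0^{s/L}F(Z(\rho))\,d\rho+O(1),\qquad0\le s\le L .
\]
If $\|Z-Z'\|\ge C/L$, then by continuity $|I_s\tau(y_Z)-I_s\tau(y_{Z'})|=1/4$ for some $s\le L$. At the time $t=I_s\tau(y_Z)\le2L$, the points $\varphi^\tau_ty_Z$ and $\varphi^\tau_ty_{Z'}$ are within $O(\epsilon)$ of $x_0u_s$ and $x_0u_{s'}$, where $\frac18\le|s-s'|\le\frac12$. So they are a definite distance apart. Since $\dim\mf P_{\mf w}=d-3$, we obtain $cL^{d-3}$ points which are separated in the Bowen metric at time $2L$. \qed

\end{document}
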